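# Counterexamples to Schmutz Schaller's systole and kissing number conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schmutz Schaller conjectured that a closed hyperbolic surface of genus $g$ has systole at most $\frac43\log g+O(1)$ and has $O(g^{4/3})$ shortest closed geodesics. We disprove both conjectures. Our surfaces exceed the first bound by a term of order $\log g/\log\log g$, and the second by the exponential of such a term. They are non-principal congruence surfaces over number fields of growing degree. With smaller constants, the systole conjecture fails in every arithmetic commensurability class, and both conjectures fail for Hurwitz surfaces.

## 1. Introduction

Let $X$ be a closed orientable hyperbolic surface of genus $g$. Its *systole* $\operatorname{sys}(X)$ is the length of a shortest closed geodesic. Its *kissing number* $\operatorname{Kiss}(X)$ is the number of unoriented closed geodesics of that length.

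### Previous results

Buser and Sarnak [BS] constructed principal congruence surfaces with $g\to\infty$ and
$$\operatorname{sys}(X)\ge \tfrac43\log g-O(1).$$
Katz, Schaps and Vishne [KSV] extended this to all arithmetic commensurability classes, and obtained $\operatorname{sys}\ge\frac43\log g$ for a family of Hurwitz surfaces. Makisumi [Ma] showed that the coefficient $\frac43$ is optimal for these constructions. The lower bound has been improved only in the additive constant. For the related problem in which every large genus must be treated, Cai [Ca] obtained $\log g-12\log\log g$.

For kissing numbers, Schmutz Schaller [S1, S2] constructed families with $\operatorname{Kiss}(X)\ge g^{4/3-\varepsilon}$. The known upper bounds are $\operatorname{sys}\le 2\log g+O(1)$ and Parlier's $\operatorname{Kiss}=O(g^2/\log g)$ [Pa]. See [AGM] for a recent account.

Schmutz Schaller [S3] conjectured that the congruence examples are optimal. We use the formulation in [Pa] and [BM].

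**Systole conjecture.** There is a constant $A$ such that $\operatorname{sys}(X)\le\frac43\log g+A$ for all $X$.

**Kissing number conjecture.** There is a constant $A'$ such that $\operatorname{Kiss}(X)\le A'g^{4/3}$ for all $X$.

### New results

**Theorem A.** *There is a sequence of closed arithmetic hyperbolic surfaces $X$, of genus $g\to\infty$, such that*
$$\operatorname{sys}(X)\ \ge\ \frac43\log g+\Big(\frac{8\log 2}{9}-o(1)\Big)\frac{\log g}{\log\log g}$$
*and*
$$\operatorname{Kiss}(X)\ \ge\ g^{4/3}\exp\left(\Big(\frac{2\log 2}{9}-o(1)\Big)\frac{\log g}{\log\log g}\right).$$
*In particular, both conjectures are false.*

**Theorem B.** *Every commensurability class of closed arithmetic hyperbolic surfaces contains a sequence with $g\to\infty$ and*
$$\operatorname{sys}(X)\ge\frac43\log g+c\,\frac{\log g}{\log\log g},$$
*where $c>0$ depends on the class. There is also a sequence of Hurwitz surfaces satisfying both this inequality and $\operatorname{Kiss}(X)\ge g^{4/3+c/\log\log g}$, for some $c>0$.*

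Our gains are of lower order than the main terms. We do not decide whether the coefficient or the exponent $\frac43$ can itself be increased.

**A conflicting claim.** The recent preprint [BM] announces a proof of the systole conjecture in large genus. That argument cannot be correct. Its Proposition 3.3, applied with $f(x)=0.9\log x$, would give $\operatorname{sys}\le1.1\log g+O(1)$ for all surfaces, which already contradicts [BS].

### Method

Our use of fields of growing degree in Theorem A comes from the construction of large isospectral families by Belolipetsky and Linowitz [BLi], which builds on [BLu]. They fix the Lie group and let the degree $d$ of the field of definition grow, while keeping the root discriminant small and prescribing how a rational prime decomposes. The field then costs only a factor $\exp(O(d\log d))$ in volume. In exchange, the congruence quotient has many subgroups whose intersections with conjugacy classes can be controlled. They use an inert prime to make these intersections equal in size. We use split primes to make them empty for all short conjugacy classes.

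The main ingredient is a positivity argument, which is easiest to see over $\mathbb Q$. Choose $N$ divisible by distinct odd primes $p_1,\dots,p_m$, with $N/p_i\equiv2\pmod{p_i^2}$ for each $i$. Enlarge the principal congruence subgroup of level $N$ by allowing $\gamma\equiv\pm1\pmod{p_i}$, with independent signs. This divides the area by $2^m$. If $I$ is the set of indices where the sign is $-1$, then
$$\frac{2-\operatorname{tr}\gamma}{N^2}\equiv\sum_{i\in I}\frac1{p_i^2}\pmod 1.$$
The terms on the right are positive and have sum less than $\frac12$, so they cannot cancel. Hence every $\gamma\ne1$ has $|2-\operatorname{tr}\gamma|\ge N^2/\max p_i^2$. If $\max p_i$ is polynomial in $m$, the area has dropped exponentially in $m$, while the trace bound has dropped only polynomially.

Over any fixed field, the prime ideal theorem limits the number of available signs to $(\frac13+o(1))\log g/\log\log g$. Fields of growing degree let us use twice as many, and this gives the constants in Theorem A.

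## 2. Preliminaries

Let $k$ be a totally real field of degree $d$, with ring of integers $\mathfrak o$, different $\mathfrak d$, discriminant $D$ and root discriminant $\Delta=D^{1/d}$. We write $x_1,\dots,x_d$ for the real conjugates of $x\in k$, and $\operatorname{Tr}$ and $\mathrm N$ for the absolute trace and norm.

Let $B$ be a quaternion division algebra over $k$ that is split at the first real place and ramified at the other real places. Let $\mathcal O$ be a maximal order of $B$. Its norm one group $\mathcal O^1$ is a cocompact lattice in $\mathrm{SL}_2(\mathbb R)$. Every commensurability class of closed arithmetic surfaces arises in this way.

Let $\gamma\in\mathcal O^1$ have reduced trace $t$. Then $|t_j|\le2$ for $j\ge2$. If $|t_1|>2$, then $\gamma$ has translation length $2\operatorname{arccosh}(|t_1|/2)$. Since $\operatorname{nrd}(\gamma\mp1)=2\mp t$, we have $t=2$ only for $\gamma=1$. The same identity gives the classical congruence used in [BS, KSV]: for every ideal $\mathfrak a$,
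$$\gamma\equiv\pm1\pmod{\mathfrak a\mathcal O}\quad\Longrightarrow\quad t\equiv\pm2\pmod{\mathfrak a^2}.\tag{1}$$

We use the following published results.

**(F1) Strong approximation** [Vo, Ch. 28]. The group $\mathcal O^1$ is dense in $\prod_{\mathfrak p}\mathcal O_{\mathfrak p}^1$.

**(F2) The area formula** [Vo, Ch. 39]. With the product taken over the finite primes ramified in $B$,
$$\operatorname{area}(\mathcal O^1\backslash\mathbb H^2)=\frac{8\pi D^{3/2}\zeta_k(2)}{(4\pi^2)^d}\prod_{\mathfrak p}(\mathrm N\mathfrak p-1).$$
Note that $1\le\zeta_k(2)\le\zeta(2)^d$.

**(F3) Eichler's embedding formula** [Vo, Thm. 30.4.7, Prop. 30.5.3, §28.5]. Suppose $B$ is unramified at all finite places. Let $K/k$ be a quadratic extension that is complex above the places $2,\dots,d$, and let $S$ be an $\mathfrak o$-order in $K$ with class number $h(S)$. For each right ideal class of a maximal order, count the optimal embeddings of $S$ into its left order, up to conjugation by units. These counts sum to $h(S)$. The number of ideal classes is the ray class number of $k$ modulo the ramified real places, which is at most $2^dh_k$. Hence some maximal order $\mathcal O$ admits at least $h(S)/(2^dh_k)$ embeddings of $S$ that are pairwise non-conjugate under $\mathcal O^\times$.

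**(F4) Residues of zeta functions.** Let $F$ be a number field of degree $n\ge2$ and absolute discriminant $D_F$, and put $\kappa_F=\operatorname{Res}_{s=1}\zeta_F(s)$. By [Lo],
$$\kappa_F\le\Big(\frac{e\log D_F}{2(n-1)}\Big)^{n-1}.$$
If $F$ has no quadratic subfield, then by [St, Lemmas 4 and 8],
$$\kappa_F\ge \frac{c_0}{n!\,\log D_F}$$
for an absolute constant $c_0>0$.

We also need representatives of residue classes with controlled conjugates.

**Lemma 1.** *Let $n$ be a positive integer and put $U=(4d\Delta n)^d$.*

1. *Every class in $\mathfrak o/n\mathfrak o$ contains an element $\beta$ with $U\le\beta_1\le3U$ and $1\le\beta_j\le\frac32$ for $j\ge2$.*
2. *Every class in $\mathfrak d^{-1}/n\mathfrak d^{-1}$ contains an element $\xi$ with $|\xi_j|\le dn$ for all $j$.*

*Proof.* Let $\mathfrak j$ be a fractional ideal, and let $w_1,\dots,w_d>0$ satisfy $\prod w_j\ge(d\Delta)^d\,\mathrm N\mathfrak j$. The lattice $\Lambda=\{(x_j/w_j)_j:x\in\mathfrak j\}$ has dual
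$$\Lambda^*=\{(w_jy_j)_j:y\in\mathfrak j^{-1}\mathfrak d^{-1}\}.$$
By the inequality of arithmetic and geometric means, every nonzero vector of $\Lambda^*$ has length at least
$$\sqrt d\,\Big(\frac{\prod w_j}{D\,\mathrm N\mathfrak j}\Big)^{1/d}\ge d.$$
By Banaszczyk's theorem [Ba], the covering radius of $\Lambda$ times the minimum of $\Lambda^*$ is at most $d/2$. So the covering radius is at most $\frac12$. Hence every box with half-widths $w_j$ meets every translate of $\mathfrak j$.

For part 1, take $\mathfrak j=n\mathfrak o$, $w_1=U$, and $w_j=\frac14$ for $j\ge2$. For part 2, take $\mathfrak j=n\mathfrak d^{-1}$ and all $w_j=dn$. ∎

## 3. Adjoining signs to a principal congruence subgroup

**Definition.** An *admissible datum of length $m$* consists of:

- an element $\beta\in\mathfrak o$, an odd integer $r\ge3$, and an element $\xi\in\mathfrak d^{-1}$;
- a factorization $\beta\mathfrak o=\mathfrak a_0\mathfrak a_1\cdots\mathfrak a_m$ into pairwise coprime ideals, where $\mathfrak a_1,\dots,\mathfrak a_m$ are proper and prime to $2$.

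These must satisfy two conditions.

**(a)** We have $\beta\equiv2\pmod{r^2}$, $\beta_1\ge3$, and $1\le\beta_j\le\frac32$ for $j\ge2$. In particular, $\beta$ is prime to $r$.

**(b)** For $1\le i\le m$, choose $e_i\in\mathfrak o$ with $e_i\equiv1\pmod{\mathfrak a_i^2}$ and $e_i\equiv0\pmod{(r\beta)^2\mathfrak a_i^{-2}}$. Then there are real numbers $\theta_i$ with
$$\theta_i\equiv\operatorname{Tr}\Big(\frac{4e_i\xi}{(r\beta)^2}\Big)\pmod{\mathbb Z},\qquad \theta_i>\frac4{r^2}\sum_{j=1}^d|\xi_j|,\qquad\sum_{i=1}^m\theta_i\le\frac12.$$

Condition (b) does not depend on the choice of the $e_i$, because $\operatorname{Tr}(\xi\mathfrak o)\subset\mathbb Z$.

Given such a datum and any maximal order $\mathcal O$, define
$$\Gamma=\{\gamma\in\mathcal O^1:\ \gamma\equiv1 \bmod\mathfrak a_0,\quad \gamma\equiv\pm1 \bmod\mathfrak a_i\ \ (1\le i\le m),\quad \gamma\equiv\pm1\bmod r\}.$$
The $m+1$ signs are independent. The group $\Gamma$ is normal in $\mathcal O^1$. Put
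$$X=\Gamma\backslash\mathbb H^2,\qquad L=4\operatorname{arccosh}(\beta_1/2),\qquad E=d\log(dr\Delta\log\beta_1).$$
Then $2\cosh(L/2)=\beta_1^2-2$, $L=4\log\beta_1+O(1)$, and $E\ge d$.

In this section, implied constants are absolute when $B$ is unramified at all finite places. Otherwise they depend only on $B$.

### 3.1. The systole

**Proposition 2.** *Suppose $r\beta$ is prime to the finite primes ramified in $B$. Then every $\gamma\ne1$ in $\Gamma$ is hyperbolic, with translation length at least $L$. Thus $X$ is a closed hyperbolic surface. Its genus $g$ satisfies*
$$\log g=\log[\mathcal O^1:\pm\Gamma]+O(E)=3\log\beta_1-m\log2+O(E),\tag{2}$$
*and consequently*
$$\operatorname{sys}(X)\ge\tfrac43\log g+\tfrac43m\log2-O(E).\tag{3}$$

*Proof.* Let $\gamma\in\Gamma$ have trace $t$ with $|t_1|\le\beta_1^2-2$. We show that $t=2$ or $t=2-\beta^2$.

Let $I$ be the set of $i\ge1$ with $\gamma\equiv-1\pmod{\mathfrak a_i}$. Put $\epsilon=1$ if $\gamma\equiv-1\pmod r$, and $\epsilon=0$ otherwise. Then
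$$2-t-\epsilon\beta^2\equiv4\sum_{i\in I}e_i\pmod{(r\beta)^2}.\tag{4}$$
Indeed, (1) gives this congruence modulo each $\mathfrak a_i^2$, $0\le i\le m$. It also gives it modulo $r^2$, since $\beta^2\equiv4\pmod{r^2}$.

Put $z=(2-t)/\beta^2-\epsilon$. Our assumption on $t_1$ gives $|z_1|\le2$. For $j\ge2$ we have $0\le2-t_j\le4$ and $\beta_j\ge1$, so $|z_j|\le4$. Therefore
$$\big|\operatorname{Tr}(\xi z/r^2)\big|\le\frac4{r^2}\sum_j|\xi_j|.$$
On the other hand, (4) gives
$$\operatorname{Tr}(\xi z/r^2)\equiv\sum_{i\in I}\theta_i\pmod{\mathbb Z}.$$
If $I$ were nonempty, then by (b) the last sum would be at distance more than $4r^{-2}\sum_j|\xi_j|$ from $\mathbb Z$. Hence $I=\emptyset$.

Now (4) says that $z/r^2$ is an algebraic integer. All its conjugates have absolute value at most $4/9$, so $z=0$. Thus $t=2$ or $t=2-\beta^2$. It follows that every $\gamma\neq1$ in $\Gamma$ has $|t_1|\ge\beta_1^2-2>2$. This proves the first assertion, and shows in particular that $-1\notin\Gamma$.

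The signs define a homomorphism $\Gamma\to\{\pm1\}^{m+1}$. It is surjective by (F1), and its kernel is the principal congruence subgroup of level $r\beta$. Using (F1) again,
$$[\mathcal O^1:\pm\Gamma]=2^{-m-2}\,|\mathrm{SL}_2(\mathfrak o/r\beta)|=2^{-m-2}\,\mathrm N(r\beta)^3\prod_{\mathfrak p\mid r\beta}(1-\mathrm N\mathfrak p^{-2}).$$
The product lies between $\zeta(2)^{-d}$ and $1$, and $\log\mathrm N(r\beta)=\log\beta_1+O(E)$. By (F2), $\log\operatorname{area}(\mathcal O^1\backslash\mathbb H^2)=O(E)$. Gauss–Bonnet now gives (2). Finally, (3) follows from (2) and $\operatorname{sys}(X)\ge L$. ∎

### 3.2. The kissing number

**Proposition 3.** *Suppose $d\ge3$ is odd and $B$ is unramified at all finite places. For every admissible datum, the maximal order $\mathcal O$ can be chosen so that $\operatorname{sys}(X)=L$ and*
$$\log\operatorname{Kiss}(X)\ge\tfrac43\log g+\tfrac13m\log2-O(E).\tag{5}$$

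*Proof.* We count conjugacy classes in $\Gamma$ with trace $\tau=2-\beta^2$.

**Step 1: a quadratic order.** Let $K=k(\lambda)$, where $\lambda^2-\tau\lambda+1=0$. The number $\tau^2-4=\beta^2(\beta^2-4)$ is positive at the first place and negative at the others. So $K$ has two real places and $d-1$ complex places.

The field $K$ has no quadratic subfield $F$. Otherwise, as $d$ is odd, we would have $K=kF$, and $K$ would be totally real or totally imaginary.

Choose $a\in\mathfrak o$ with $a\equiv1\pmod{\beta^2}$ and $a\equiv-1\pmod{r^2}$, and put $\omega=(\lambda-a)/(r\beta)$. We have $\tau\equiv2\pmod{\beta^2}$ and $\tau\equiv-2\pmod{r^2}$. Hence the relative trace and norm of $\omega$, namely
$$\frac{\tau-2a}{r\beta}\qquad\text{and}\qquad\frac{1-a\tau+a^2}{(r\beta)^2},$$
lie in $\mathfrak o$. So $S=\mathfrak o[\omega]$ is an order containing $\lambda$, with relative discriminant $(\beta^2-4)/r^2$.

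Let $\mathcal D$ be the absolute value of the norm of this discriminant, and let $\mathfrak f\subset\mathfrak o$ be the conductor of $S$. Condition (a) and the discriminant formula give
$$\beta_1^2r^{-2d}\le\mathcal D\le\beta_1^2,\qquad \mathrm N\mathfrak f\le\beta_1,\qquad D_K(\mathrm N\mathfrak f)^2=D^2\mathcal D.\tag{6}$$

**Step 2: its class number.** The class number formula for orders [Ne, Thm. I.12.12] gives
$$h(S)\ge\frac{h_K\,\mathrm N\mathfrak f\;\Pi}{[\mathfrak o_K^\times:S^\times]},\qquad\text{where }\ \Pi=\prod_{\mathfrak p\mid\mathfrak f}\Big(1-\frac1{\mathrm N\mathfrak p}\Big).$$
At most $\log_2\beta_1$ rational primes divide $\mathrm N\mathfrak f$, and at most $d$ primes of $k$ lie above each. Hence $\Pi\ge(1+\log_2\beta_1)^{-d}$.

The group $S^\times$ contains $\mathfrak o^\times$ and $\lambda$. We have $\log|\lambda|=\pm L/2$ at the real places of $K$, and $|\lambda|=1$ at the complex places. Compute the regulator of $\langle\mathfrak o^\times,\lambda\rangle$ by omitting one real place. The matrix is block triangular, and its determinant has absolute value $(L/2)\,2^{d-1}R_k$. Since the only roots of unity in $K$ are $\pm1$, we get
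$$[\mathfrak o_K^\times:S^\times]\le2^{d-2}L\,R_k/R_K.$$
The analytic class number formulas for $K$ and $k$, together with (6), now give
$$\frac{h(S)}{h_k}\ge\frac{\kappa_K}{\kappa_k}\cdot\frac{\sqrt{D\mathcal D}\;\Pi}{(2\pi)^{d-1}L}.$$
By (F4) and (6), $\kappa_K/\kappa_k\ge e^{-O(E)}$. Therefore $h(S)/h_k\ge\beta_1e^{-O(E)}$.

**Step 3: conjugacy classes.** By (F3), some maximal order $\mathcal O$ admits at least $\beta_1e^{-O(E)}$ pairwise non-conjugate embeddings $\phi:S\to\mathcal O$. For each of them, the element
$$\gamma=\phi(\lambda)=a+r\beta\,\phi(\omega)$$
has norm $1$ and trace $\tau$. It is congruent to $1$ modulo $\beta$ and to $-1$ modulo $r$, so it lies in $\Gamma$. Its translation length is $L$, and hence $\operatorname{sys}(X)=L$. Since $\phi(\lambda)$ determines $\phi$, these elements are pairwise non-conjugate in $\mathcal O^1$.

The $\mathcal O^1$-conjugacy class of such a $\gamma$ lies in $\Gamma$. It splits into $[\mathcal O^1:\Gamma Z]$ conjugacy classes of $\Gamma$, where $Z$ is the centralizer of $\gamma$ in $\mathcal O^1$. Write $Z=\pm\langle\gamma_*\rangle$, where $\gamma_*$ has trace $t_*$ and translation length $L_*$. Then
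$$1\le|\mathrm N(t_*^2-4)|\le4^d\sinh^2(L_*/2),$$
so $L_*\ge2^{-d}$. It follows that
$$[\Gamma Z:\pm\Gamma]\le L/L_*\le2^dL=e^{O(E)}.$$

Nontrivial conjugacy classes of $\Gamma$ correspond to oriented closed geodesics on $X$. We conclude that
$$\operatorname{Kiss}(X)\ge[\mathcal O^1:\pm\Gamma]\,\beta_1\,e^{-O(E)}.$$
Together with (2), this gives (5). ∎

It remains to construct admissible data with $m$ much larger than $E$.

## 4. A fixed field: proof of Theorem B

Fix $k$ and $B$. Constants in this section may depend on them. Let $n_0$ be an even positive integer divisible by every finite prime ramified in $B$. Fix $\xi\in\mathfrak d^{-1}$ with $\operatorname{Tr}\xi=1$. Such an element exists because $1$ is a primitive vector of $\mathfrak o$, and $\mathfrak d^{-1}$ is the dual lattice.

Let $m$ be large, and let $p_1<\dots<p_m$ be the first $m$ primes not dividing $n_0$. By Bertrand's postulate, there is a prime $r>\max(p_m,n_0)$ with
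$$r^2>4p_m^2\sum_j|\xi_j|\qquad\text{and}\qquad r=O(p_m).$$
The congruences
$$r\beta\equiv2p_i\pmod{p_i^3}\quad(1\le i\le m),\qquad\beta\equiv2\pmod{r^2},\qquad\beta\equiv1\pmod{n_0}$$
define a single class modulo $n=n_0r^2\prod p_i^3$. Choose $\beta$ in this class by Lemma 1. Then (a) holds, $r\beta$ is prime to $n_0$, and $\log\beta_1\asymp m\log m$.

Put $c_i=r\beta/p_i$, so that $c_i\equiv2\pmod{p_i^2}$. In particular, $c_i$ is prime to $p_i$. We may therefore take $\mathfrak a_i=p_i\mathfrak o$ for $1\le i\le m$, and let $\mathfrak a_0$ be the remaining factor of $\beta\mathfrak o$.

We have $4e_i\equiv c_i^2$ modulo both $p_i^2$ and $c_i^2$. Therefore
$$\frac{4e_i}{(r\beta)^2}\equiv\frac1{p_i^2}\pmod{\mathfrak o}.$$
So (b) holds with $\theta_i=p_i^{-2}$, by the choice of $r$ and because $\sum_{j\ge3}j^{-2}<\frac12$.

Here $E=O(\log m)$. By (2), $\log g\asymp m\log m$, so $m\asymp\log g/\log\log g$. Inequality (3) proves the first assertion of Theorem B.

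Now take $k=\mathbb Q(\cos\frac{2\pi}7)$, and let $B$ be unramified at all finite places. All maximal orders of $B$ are conjugate, and $\mathcal O^1/\{\pm1\}$ is the $(2,3,7)$ triangle group [El, KSV]. The image of $\Gamma$ is normal and torsion-free, so $X$ is a Hurwitz surface. Inequalities (3) and (5) prove the second assertion. ∎

## 5. Fields of growing degree: proof of Theorem A

In this section $d$ tends to infinity through powers of $3$.

### 5.1. The fields

We impose splitting in a Golod–Shafarevich tower by the method of Hajir, Maire and Ramakrishna [HMR]. Towers of this kind also underlie the recent disproof of the unit distance conjecture; see [A+].

**Lemma 4.** *For every sufficiently large power $d$ of $3$, there are a totally real field $k$ of degree $d$ and a set $\mathcal P_0$ of primes greater than $3$, all completely split in $k$, such that*
$$\Delta=d^{o(1)},\qquad\max\mathcal P_0=d^{o(1)},\qquad\sum_{p\in\mathcal P_0}\log p\gg(\log d)^{9/4}.$$

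*Proof.* Put $\ell=\lceil(\log d)^{3/4}\rceil$ and $s=\lfloor\ell^2/5\rfloor$. Let $Q$ be the product of the first $\ell$ primes congruent to $1$ modulo $3$. Then
$$\ell\le\log Q\ll\ell\log\ell=o(\log d).$$

Choose $u$ with $2s\le2^u<4s$. At least $s$ reduced residue classes modulo $2^uQ$ are congruent to $1$ modulo $Q$. By Linnik's theorem, each contains a prime of size at most $(2^uQ)^{O(1)}=d^{o(1)}$. Let $\mathcal P_0$ consist of $s$ such primes. They all exceed $Q$, so
$$\sum_{p\in\mathcal P_0}\log p\ge s\ell\gg(\log d)^{9/4}.$$

Let $G$ be the Galois group of the maximal pro-$3$ extension of $\mathbb Q$ unramified outside the primes dividing $Q$. It has generator rank $\ell$ and relation rank at most $\ell$ [Ko, Ch. 11]. The fixed field of its Frattini subgroup lies in $\mathbb Q(\zeta_Q)$, where every $p\in\mathcal P_0$ splits completely. So the Frobenius elements at these primes lie in the Frattini subgroup.

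Let $G'$ be the quotient of $G$ by the closed normal subgroup generated by these Frobenius elements. It has generator rank $\ell$ and relation rank at most $\ell+s<\ell^2/4$. By the Golod–Shafarevich theorem [Ko, Ch. 7], $G'$ is infinite. Being an infinite pro-$3$ group, it has a quotient of order $d$.

Let $k$ be the corresponding field. It is Galois of odd degree, hence totally real. Every $p\in\mathcal P_0$ splits completely in it. Its ramification is tame and confined to the primes dividing $Q$, so $\Delta\le Q$. ∎

Fix such a field $k$. Since $d-1$ is even, there is a quaternion algebra $B$ over $k$ ramified exactly at the real places $2,\dots,d$.

### 5.2. The level

Put
$$y=\max\mathcal P_0,\qquad J=y^3,\qquad Y=2dyJ,\qquad r=d^2.$$
Then $y\to\infty$, $|\mathcal P_0|\le y=d^{o(1)}$, and $Y=d^{1+o(1)}$.

Divide $\mathcal P_0$ greedily into disjoint *batches* $\mathcal B$ such that
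$$Y\le W_{\mathcal B}:=\prod_{p\in\mathcal B}p^2<Yy^2,$$
and discard the last batch if it is incomplete. Let $b$ be the number of batches, let $\mathcal P$ be their union, and put $M=\prod_{p\in\mathcal P}p$. By Lemma 4,
$$(\log d)^{5/4}\ll b\le y,\qquad\log M=\big(\tfrac12+o(1)\big)\,b\log d.\tag{7}$$

Since $r$ is a power of $3$, it is odd and prime to $M$. Lemma 1, with $n=Mr^2$, gives an element $\beta\in M\mathfrak o$ that satisfies (a) and
$$\log\beta_1=d\log M+O(d\log d).\tag{8}$$

Call a prime ideal $\mathfrak p\mid M$ *good* if $v_{\mathfrak p}(\beta)=1$, and *bad* otherwise. Every bad prime divides $\beta/M$, whose norm is $\exp(O(d\log d))$. Hence there are $O(d\log d)$ bad primes.

### 5.3. The element $\xi$

For each good $\mathfrak p$, choose $e_{\mathfrak p}\in\mathfrak o$ with $e_{\mathfrak p}\equiv1\pmod{\mathfrak p^2}$ and $e_{\mathfrak p}\equiv0\pmod{(r\beta)^2\mathfrak p^{-2}}$. Put
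$$u_{\mathfrak p}=\frac{4e_{\mathfrak p}}{(r\beta)^2}.$$
If $\mathfrak p$ lies above $p$, then $u_{\mathfrak p}$ generates $\mathfrak p^{-2}/\mathfrak o\cong\mathbb Z/p^2\mathbb Z$. For bad $\mathfrak p$, let $u_{\mathfrak p}$ be any generator of $\mathfrak p^{-2}/\mathfrak o$.

An element $\xi\in\mathfrak d^{-1}$ assigns to each $\mathfrak p\mid p$ the *label*
$$\operatorname{Tr}(\xi u_{\mathfrak p})\in p^{-2}\mathbb Z/\mathbb Z.$$
Put $\eta=d^{-1/4}$.

**Lemma 5.** *For large $d$ there is $\xi\in\mathfrak d^{-1}$, with $|\xi_j|\le dy^3$ for all $j$, that has the following property. For every $p\in\mathcal P$, each element of $p^{-2}\mathbb Z/\mathbb Z$ is the label of at least $(1-\eta)d/p^2$ primes above $p$.*

*Proof.* For each $p\in\mathcal P$, Lemma 1 gives a set of representatives of $\mathfrak d^{-1}/p^2\mathfrak d^{-1}$ whose conjugates are bounded by $dp^2$. Choose $\xi^{(p)}$ uniformly from this set, independently for different $p$, and put $\xi=\sum_p\xi^{(p)}$. Then $|\xi_j|\le dy^3$, and $\xi$ is uniformly distributed modulo $p^2\mathfrak d^{-1}$ for each $p\in\mathcal P$.

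The trace pairing identifies $\mathfrak d^{-1}/p^2\mathfrak d^{-1}$ with the character group of
$$p^{-2}\mathfrak o/\mathfrak o=\bigoplus_{\mathfrak p\mid p}\mathfrak p^{-2}/\mathfrak o.$$
So for fixed $p$, the labels of the $d$ primes above $p$ are independent and uniform. The number of occurrences of a given label has mean $d/p^2$ and variance at most $d/p^2$. By Chebyshev's inequality, it is less than $(1-\eta)d/p^2$ with probability at most $p^2/(\eta^2d)$.

Summing over all $p$ and all labels, the probability of failure is at most $y^5d^{-1/2}=o(1)$. ∎

Fix such a $\xi$.

### 5.4. The factorization

We now group the primes dividing $M$ into blocks whose labels have a small positive sum modulo $1$.

Fix a batch $\mathcal B$. For $1\le n\le J$, write the partial fraction decomposition
$$\frac n{W_{\mathcal B}}\equiv\sum_{p\in\mathcal B}\frac{c_p(n)}{p^2}\pmod{\mathbb Z},\qquad c_p(n)\equiv n\,(W_{\mathcal B}/p^2)^{-1}\pmod{p^2}.$$
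A *block of type $(\mathcal B,n)$* consists of one prime above each $p\in\mathcal B$, where the prime above $p$ has label $c_p(n)/p^2$.

Put
$$\nu=\Big\lfloor\frac{(1-\eta)d}{J+y^2}\Big\rfloor.$$
We can choose $\nu$ blocks of every type so that all the chosen blocks are disjoint. Indeed, for fixed $p$, the function $c_p(n)$ takes each value for at most $J/p^2+1$ integers $n\in[1,J]$. So the number of primes above $p$ needed with any given label is at most
$$\nu\Big(\frac J{p^2}+1\Big)\le\frac{(1-\eta)d}{p^2},$$
and Lemma 5 supplies that many.

This gives $bJ\nu=(1-o(1))bd$ disjoint blocks. Discard the blocks that contain a bad prime. By (7), this removes $O(d\log d)=o(bd)$ blocks. So the number $m$ of remaining blocks satisfies
$$m=(1-o(1))\,bd,\qquad m\le bd.\tag{9}$$

Let $\mathfrak a_i$ be the product of the primes in the $i$th remaining block, and let $\mathfrak a_0$ be the remaining factor of $\beta\mathfrak o$. These ideals are pairwise coprime, because the blocks are disjoint and contain only good primes.

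We verify (b). We may take $e_i=\sum_{\mathfrak p\mid\mathfrak a_i}e_{\mathfrak p}$. If the $i$th block has type $(\mathcal B,n)$, then
$$\operatorname{Tr}\Big(\frac{4e_i\xi}{(r\beta)^2}\Big)=\sum_{\mathfrak p\mid\mathfrak a_i}\operatorname{Tr}(\xi u_{\mathfrak p})\equiv\frac n{W_{\mathcal B}}\pmod{\mathbb Z}.$$
So we set $\theta_i=n/W_{\mathcal B}$. These numbers satisfy
$$\sum_i\theta_i\le\frac{bdJ}{Y}\le\frac12.$$
Moreover,
$$\theta_i\ge\frac1{Yy^2}=d^{-1-o(1)},\qquad\text{whereas}\qquad\frac4{r^2}\sum_j|\xi_j|\le\frac{4y^3}{d^2}=d^{-2+o(1)}.$$
Hence the datum is admissible for large $d$.

### 5.5. Conclusion

By (7), (8) and (9),
$$m=d^{1+o(1)},\qquad\log\beta_1=\big(\tfrac12+o(1)\big)\,m\log d,\qquad E=O(d\log d)=o(m).$$
Choose $\mathcal O$ as in Proposition 3. By (2),
$$\log g=\big(\tfrac32+o(1)\big)\,m\log d.$$
In particular, $g\to\infty$ and $\log\log g=(1+o(1))\log d$. Therefore
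$$m=\Big(\frac23+o(1)\Big)\frac{\log g}{\log\log g}.$$
Substituting this into (3) and (5) gives the two inequalities of Theorem A. ∎
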